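# Liberation flows, $L^2$-torsion, and non-free subfactors of free group factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give the first von Neumann algebras whose 1-bounded entropy $h$ is finite and nonzero. For a family of finitely presented groups we prove that $h(L\Gamma)$ equals minus the $L^2$-torsion of $\Gamma$. For example,
$$h\big(L\langle x,y,t\mid [t,y],\,[t,x^2yx]\rangle\big)=\log(2/\sqrt3).$$
We also show that every number in $(0,\infty)$ is the entropy of a subfactor of $L(\mathbb F_2)$. Hence the Nielsen–Schreier theorem fails for nonamenable subfactors of free group factors. Both proofs use deterministic liberation flows, which also give matching large deviation bounds at speed $N^2$ for word maps on $U(N)$.

## 1. Introduction

Ueda [U1] introduced the matrix liberation process in order to count unitary microstates at speed $N^2$ by moving them with Voiculescu's liberation dynamics [V3]. He proved a large deviation upper bound, and later matching lower bounds along polynomial drifts [U2].

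A central purpose of such counts is to produce numerical invariants of von Neumann algebras. Two long-standing hopes for the theory have recently failed. Microstates and non-microstates free entropy can differ even when both are finite ([O2]; see also [Je]). Free entropy dimension is not an invariant, because the free group factors are isomorphic [O1].

One count is an invariant: the *1-bounded entropy* $h(M)$ of Jung and Hayes [J1, H1], which measures the number of unitary orbits of microstates. The best previous results on its values are as follows.

- $h=0$ for diffuse amenable algebras, and $h=\infty$ for interpolated free group factors [J1, H1].
- $h(L\Gamma)<\infty$ for infinite finitely presented sofic groups with $\beta_1^{(2)}=0$ (Jung [J2], Shlyakhtenko [Sh1]). Also $h<\infty$ for property (T) factors (Hayes, Jekel and Kunnawalkam Elayavalli [HJK]). These results give no positive lower bound.
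- A diffuse subalgebra of a free group factor has $h=0$ if and only if it is amenable. This is the solution of the Peterson–Thom conjecture [H2, BC, BoC].

Two basic questions remained open.

1. Is there any $M$ with $0<h(M)<\infty$ [HJK, §1.1]? In other words, is $h$ a real-valued invariant or only a dichotomy?
2. Is every nonamenable subfactor of a free group factor an interpolated free group factor? Peterson asked the related question whether every finitely generated nonamenable subalgebra has a finite generating set with $\delta_0>1$ (see the introduction of [H1]).

We answer the first question positively, and both parts of the second negatively.

### Results

Let $F$ be free on $x_1,\dots,x_d$, and let $w=(w_1,\dots,w_d)$ freely generate a subgroup $H$. Write $\partial g\in(\mathbb ZF)^d$ for the row of Fox derivatives of $g$. Thus $\partial x_j=e_j$ and $\partial(gg')=\partial g+g\,\partial g'$.

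Let $J$ be the matrix with rows $\partial w_i$, acting on $\ell^2(F)^d$. Let $\mu$ be the spectral measure of $|J|$ for $\mathrm{Tr}\otimes\tau$. When $\ker J=0$, put
$$\Delta=\int\log\lambda\,d\mu(\lambda).$$
This is the logarithm of the Fuglede–Kadison determinant of $J$. It is finite because $F$ is residually finite [L, Ch. 13].

**Theorem A.** *Assume that $\ker J=0$ and that*
$$\partial g\notin L(F)^dJ\quad\text{for every }g\in F\setminus H.\tag{$*$}$$
*Let $\Gamma=\langle x_1,\dots,x_d,t\mid [t,w_1],\dots,[t,w_d]\rangle$, and let $\rho^{(2)}$ denote $L^2$-torsion. Then*
$$h(L\Gamma)=\Delta=-\rho^{(2)}(\Gamma).$$

**Corollary.** *For $d\ge2$ let*
$$\Gamma_d=\big\langle x,y_1,\dots,y_{d-1},t\ \big|\ [t,y_1],\dots,[t,y_{d-1}],\ [t,\,x(xy_1)\cdots(xy_{d-1})x]\big\rangle .$$
*Then*
$$h(L\Gamma_d)=\tfrac d2\log d-\tfrac{d-1}2\log(d+1).$$
*The $L\Gamma_d$ are pairwise non-isomorphic $\mathrm{II}_1$ factors with trivial fundamental group.*

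**Theorem B.** *For every $c\in(0,\infty)$ there is a $\mathrm{II}_1$ subfactor of $L(\mathbb F_2)$ with $h=c$. These subfactors are nonamenable and pairwise non-isomorphic. They have trivial fundamental group, and none is an interpolated free group factor. At least one is finitely generated, and all its finite generating sets have $\delta_0\le1$.*

Theorem A rests on a two-sided large deviation estimate. Let $m$ denote Haar probability measure. Call a sequence of Borel sets $A_N\subset U(N)^d$ *regular* if $\sup_{U\in A_N}|\mathrm{tr}\,g(U)|\to0$ for every $g\ne e$. Write $A^\gamma$ for the closed $\gamma$-neighbourhood of $A$ in the normalized Hilbert–Schmidt norm.

**Theorem C.** *Assume $\ker J=0$, and let $\gamma>0$.*

1. *For every regular $\Omega_N$ there is a regular $E_N\subset w(\Omega_N)^\gamma$ with $m(E_N)\ge e^{-o(N^2)}m(\Omega_N)$.*
2. *For every regular $E_N$ there is a regular $\Omega_N$ with $w(\Omega_N)\subset E_N^\gamma$ and $m(\Omega_N)\ge e^{-o(N^2)}m(E_N)$.*

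The sets here may be exponentially rare. We will apply the theorem near block-diagonal tuples.

**Credit and scope.** The trace-preserving flows of Lemma 1(a), and their use to multiply a word by a free unitary, come from OpenAI's isomorphism proof [O1]. Related constructions are due to Shlyakhtenko [Sh2]. The iteration in Lemma 3 follows Jung's method [J2]. The main new ingredients are the volume estimates of Theorem C, the relative freeness in Lemma 2(c), the sharp local constants in §5, and the square-root estimate in Lemma 5. We do not prove the full large deviation principle sought in [U1], and we make no claim about finite-index subfactors.

## 2. Preliminaries

For tuples, $\|\cdot\|_2$ is the $\ell^2$-sum of the tracial 2-norms and $\|\cdot\|$ is the largest operator norm. Products and functions of tuples are taken coordinatewise. For a matrix over a group ring, $\|\cdot\|_2$ is the $\ell^2$-norm of all its coefficients. Embeddings are unital and trace-preserving. A *free Haar tuple* is a tuple of freely independent Haar unitaries.

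A *family* is a sequence of Borel sets $A_N$ of matrix tuples, bounded in operator norm. It *converges* to a tuple $a$ if every $*$-moment converges uniformly on $A_N$. Empty sets are allowed, so everything below applies along subsequences. We replace images of sets by their closures when needed for measurability.

We use uniform asymptotic freeness [V2] in the following form.

**(AF)** If $A_N$ converges to $a$, there are Borel sets $G_N\subset A_N\times U(N)^p$ converging to $(a,z)$, where $z$ is a free Haar tuple free from $a$. For large $N$, every fibre of $G_N$ over $A_N$ has measure at least $1/2$. The same holds for GUE measure, with matrices of norm at most $3$ and a free semicircular limit.

**Entropy.** Let $X$ be a finite tuple in $M$. Given a finite tuple $Y$ in $M$ and a neighbourhood $\mathcal O$ of the law of $(X,Y)$, consider the $X$-components of the norm-bounded $N\times N$ tuples with law in $\mathcal O$. Let $K^{\rm orb}_{\varepsilon,N}$ be the least number of $\varepsilon$-neighbourhoods of unitary conjugation orbits that cover them. Put
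$$h_\varepsilon(X:M)=\inf_{Y,\mathcal O}\limsup_N N^{-2}\log K^{\rm orb}_{\varepsilon,N},\qquad h(M)=\sup_{X,\varepsilon}h_\varepsilon(X:M).$$

We use these facts from [H1, Appendix A].

- It suffices to take $X$ from a fixed generating set.
- If $h(M)<\infty$, every finite generating set has $\delta_0\le1$.
- Instead of dividing by conjugation, one may fix microstates for a diffuse element.

Explicitly, suppose $M$ is generated by unitaries $(x,t)$ with $t$ Haar, and that unitaries $T_N$ converge in law to $t$. Let $\Xi_N(\mathcal O)$ be the set of $U\in U(N)^d$ such that the law of $(U,T_N)$ lies in $\mathcal O$. Then
$$h(M)=\sup_\varepsilon\inf_{\mathcal O}\limsup_N N^{-2}\log K_\varepsilon(\Xi_N(\mathcal O)),\tag{1}$$
where $K_\varepsilon$ is the $\|\cdot\|_2$-covering number.

For $\mathrm{II}_1$ factors, [HJK, Proposition 1.3] gives
$$h(M^s)=s^{-2}h(M).\tag{2}$$
Thus $0<h(M)<\infty$ forces the fundamental group to be trivial.

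Finally, $U(N)$ has operator-norm $\delta$-nets of size $(C/\delta)^{N^2}$, and its $\|\cdot\|_2$-balls of radius $\delta$ have measure at most $(C\delta)^{N^2}$ [Sz].

## 3. Liberation flows

For a unitary $d$-tuple $U$ and $k\in\mathbb RF$, put
$$k_UX=\sum_gk(g)\,g(U)Xg(U)^*,$$
and extend this notation to matrices over $\mathbb RF$. Given $B\in M_{d\times r}(\mathbb RF)$ and bounded self-adjoint $S=(S_1,\dots,S_r)$, consider the equation
$$\dot U_j=i\,(B_US)_j\,U_j .$$
Its solutions are unitary, exist for all time, and are real-analytic. Denote the flow by $\Phi^{B,S}_s$. The Leibniz rule gives
$$\tfrac{d}{ds}\,g(U)=i\big((\partial g\,B)_US\big)\,g(U).\tag{3}$$

**Lemma 1.** *Suppose that $L(F),S_1,\dots,S_r$ are free, that $\tau(S_a)=0$, and that $\|S_a\|_2=\sigma$. Put $x(s)=\Phi_s^{B,S}(x)$.*

(a) *The tuple $(x(s),S)$ has the same law as $(x,S)$. In particular, $\|k_{x(s)}S\|_2=\sigma\|k\|_2$ for every row $k\in(\mathbb RF)^r$.*

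(b) *We have $E_{L(F)}\,g(x(s))=\varphi_s(g)\,g$, where*
$$\varphi_s(g)=1-\tfrac12s^2\sigma^2\|\partial g\,B\|_2^2+O(s^3).$$

(c) *Suppose a family of matrix tuples $(U,S')$ converges to $(x,S)$. Then $(U,S',\Phi_s^{B,S'}(U))$ converges to $(x,S,x(s))$, jointly with any further jointly convergent matrices. The Jacobian of $\Phi_s^{B,S'}$ at $U$ is $e^{o(N^2)}$, uniformly on the family.*

*Proof.* Part (a) is the argument of [O1, §3], with several driving variables. The elements $S_{a,g}=gS_ag^{-1}$ are free. If $Q$ is the von Neumann algebra they generate, the subspaces $Qg$ are mutually orthogonal.

Let $\mathcal D$ be the derivation of $\mathbb CF*\mathbb C\langle S\rangle$ defined by the equation. It preserves the $F$-grading in which $S$ has degree $e$, and $\tau$ vanishes outside degree $e$. An element $P$ of degree $e$ is a polynomial in the $S_{a,g}$. By (3),
$$\mathcal DS_{a,g}=i[Y_{a,g},S_{a,g}],$$
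where $Y_{a,g}$ is a real linear combination of the other $S_{a',g'}$.

Conjugating one free variable by a unitary in the algebra of the others does not change the joint law. (Infinitesimally, the liberation gradient vanishes at freeness.) Applying this to each variable in turn gives $\tau(\mathcal DP)=0$. Hence $\tau\circ\mathcal D^n=0$ for all $n\ge1$, and analyticity proves (a).

The flow keeps $g(x(s))$ in $Qg$. So (b) holds with $\varphi_s(g)=\tau(g(x(s))g^{-1})$. The first derivative at $0$ vanishes because the $S_a$ are centered. Since $\tau\circ\mathcal D=0$, the second derivative is $-\|\mathcal Dg\|_2^2$.

For (c), Euler's scheme approximates the flow in operator norm by polynomials, with errors independent of $N$. This gives the convergence.

Compute the divergence of the vector field in a right-invariant frame. It is a fixed finite linear combination of traces of maps $X\mapsto i[pXp^*,A]$, where $p$ is a word in $U$ and $A=g(U)S'_ag(U)^*$. Such a trace equals
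$$iN^2\big(\mathrm{tr}(p)\,\mathrm{tr}(p^*A)-\mathrm{tr}(Ap)\,\mathrm{tr}(p^*)\big).$$
This is $O(N^2)$. By (a) it is $o(N^2)$ at each time along the flow, since the $S_a$ are centered and free from $L(F)$. Liouville's formula and dominated convergence finish the proof. ∎

When $r=d$, equation (3) gives
$$\tfrac d{ds}\big(e^{-isS}w(x(s))\big)=i\,e^{-isS}\big((JB-1)_{x(s)}S\big)\,w(x(s)).\tag{4}$$
Therefore
$$\|w(x(1))-e^{iS}w(x)\|_2\le\sigma\|JB-1\|_2.\tag{5}$$

We will often take $S=\arg z$ for a free Haar tuple $z$, so that $\sigma=\pi/\sqrt3$. The function $\arg$ is bounded and continuous off a Haar-null set. Hence convergence to $z$ implies joint convergence to $(z,\arg z)$.

## 4. Large deviations for word maps

Throughout §§4–6 we assume $\ker J=0$. As $J$ is a square matrix over a finite von Neumann algebra, it has dense range. So $\|JB-1\|_2$ can be made arbitrarily small with $B\in M_d(\mathbb RF)$.

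**Lemma 2.** *Let $\gamma>0$. There are an integer $p$ and a Borel map $\Psi(V,Z)$ from unitary $(d+p)$-tuples to unitary $d$-tuples, given by the same formula in every tracial von Neumann algebra, with the following properties. Let $(v,z)$ be a free Haar tuple and put $u'=\Psi(v,z)$.*

(a) *The tuple $u'$ is free Haar, and $\|w(u')-v\|_2<\gamma$.*

(b) *On any regular family $G_N\subset U(N)^{d+p}$, the tuple $(V,Z,\Psi(V,Z))$ converges to $(v,z,u')$, jointly with any further jointly convergent matrices. Moreover $m(\Psi(G_N))\ge e^{-o(N^2)}m(G_N)$.*

(c) *If $(*)$ holds and $L\subset F\setminus H$ is finite, then $\Psi$ can be chosen so that $\|E_{W^*(v)}\,g(u')\|_2<\gamma$ for all $g\in L$.*

*Proof.* Write $Z=(U,Z^1,\dots,Z^n)$, where $U$ is a $d$-tuple and the $Z^l$ are further tuples. Put
$$Z^0=Vw(U)^{-1},\qquad U^0=\Phi_1^{B,\arg Z^0}(U),\qquad U^l=\Phi_{n^{-1/2}}^{B',\arg Z^l}(U^{l-1}),$$
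and set $\Psi(V,Z)=U^n$. We use lower-case letters for the same construction applied to $(v,z)$.

The tuple $(u,z^0,\dots,z^n)$ is free Haar, since it arises by a change of free basis. By Lemma 1(a), so is each $(u^l,z^0,\dots,z^n)$. By (5), we can choose $B$ with $\|w(u^0)-v\|_2<\gamma/2$. For (a) alone we may take $n=0$.

The map $(V,U)\mapsto(Z^0,U)$ preserves Haar measure. Each later step is a diffeomorphism in the $U$ variable, with the $Z^l$ fixed. By Lemma 1(c), the Borel bijection
$$(V,Z)\mapsto(U^n,Z^0,\dots,Z^n)$$
changes the measure of $G_N$ by a factor $e^{o(N^2)}$. Projecting to the first coordinate cannot decrease measure. This proves (b).

For (c), fix $g\notin H$. Suppose $\|\partial g\,\xi\|_2\le C\|J\xi\|_2$ for all columns $\xi\in(\mathbb RF)^d$. Then the same bound holds on $\ell^2(F)^d$. Douglas factorization gives $\partial g\in L(F)^dJ$, contrary to $(*)$.

So we can choose $B'$, with one column for each $g\in L$, such that $\|JB'\|_2$ is arbitrarily small and all $\|\partial g\,B'\|_2$, $g\in L$, are arbitrarily large.

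Each $z^l$ is free from everything constructed before it. Applying Lemma 1(b) $n$ times gives, for every $g\in F$,
$$E_{W^*(u,v)}\,g(u^n)=\varphi_{n^{-1/2}}(g)^n\,g(u^0),\qquad \varphi_{n^{-1/2}}(g)^n\longrightarrow e^{-\sigma^2\|\partial gB'\|_2^2/2}.$$
For $g\in L$ the limit is as small as we wish, which proves (c). For $g=w_i$ it is as close to $1$ as we wish. Since
$$\|w_i(u^n)-w_i(u^0)\|_2^2=2-2\operatorname{Re}\varphi_{n^{-1/2}}(w_i)^n,$$
property (a) is retained. ∎

*Proof of Theorem C.* For part 2, apply (AF) to $E_N$ and take $\Omega_N=\Psi(G_N)$.

For part 1, (AF) gives a regular $G_N\subset\Omega_N\times U(N)^d$ with $m(G_N)\ge m(\Omega_N)/2$. Choose $B$ with $\sigma\|JB-1\|_2<\gamma$, and consider the bijection
$$(U,Z)\mapsto\big(U',\,Z^{-1}w(U')\big),\qquad U'=\Phi_1^{B,\arg Z}(U).$$
By Lemma 1, the image of $G_N$ is regular and has measure at least $e^{-o(N^2)}m(\Omega_N)$. Let $E_N$ be its projection to the second coordinate. By (5), $E_N\subset w(\Omega_N)^\gamma$ for large $N$. ∎

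## 5. The volume of one cluster of solutions

Let $\mathcal H_N$ be the space of self-adjoint $d$-tuples, of real dimension $dN^2$. Normalize its Lebesgue measure so that $X\mapsto e^{iX}U$ has Jacobian $1$ at $0$ with respect to $m$. Let $\beta_N(\delta)$ be the volume of the $\|\cdot\|_2$-ball of radius $\delta$. It is proportional to $\delta^{dN^2}$.

The map $X\mapsto e^{iX}U$ is 1-Lipschitz, so it does not increase volume. On $\{\|X\|\le\delta\}$, for small $\delta$, its Jacobian is at least $(1-C\delta)^{dN^2}$.

Conjugation by $g(U)$ has trace $N^2|\mathrm{tr}\,g(U)|^2$. Hence the singular value counting measure of $J_U$ on $\mathcal H_N$, divided by $N^2$, converges to $\mu$ uniformly on regular families.

The next two lemmas show that one cluster of solutions of $\|w(U)-V\|_2\le\delta$ has volume about $\beta_N(\delta)e^{-\Delta N^2}$.

**Lemma 3.** *For every $\eta>0$ there is $\varepsilon>0$ such that the following holds for all sufficiently small $\delta$. Let $\Omega_N$ be regular. For large $N$, every Borel set $A\subset\Omega_N$ of $\|\cdot\|_2$-diameter at most $\varepsilon$, with $w(A)$ contained in a ball of radius $\delta$, satisfies*
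$$m(A)\le\beta_N(\delta)\,e^{(-\Delta+\eta)N^2}.$$

*Proof.* Constants $C$ depend only on $w$. Let $V$ be the centre of the ball. Consider a subset of $A$ of $\|\cdot\|_2$-diameter at most $r\le\varepsilon$.

*Step 1: operator-norm control.* Subtract a fixed point of the subset. Each coordinate of the difference is the sum of a matrix of norm at most $\sqrt r$ and a matrix of rank at most $rN$ and norm at most $2$.

Matrices of the second kind factor boundedly through $\mathbb C^{\lfloor rN\rfloor}$. So they have an operator-norm $\sqrt r$-net of size $(C/\sqrt r)^{4rN^2}$. The subset therefore splits into at most $\exp(CN^2r\log\frac1r)$ pieces of operator-norm diameter at most $C\sqrt r$.

Fix $U_0$ in one piece. Write its other points as $e^{iX}U_0$, with $\|X\|_2\le2r$ and $\|X\|\le C\sqrt r$. Expanding the exponentials gives
$$\big\|w(e^{iX}U_0)\,w(U_0)^{-1}-1-iJ_{U_0}X\big\|_2\le C\|X\|\,\|X\|_2 .$$
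Let $c$ be the self-adjoint part of $-i(Vw(U_0)^{-1}-1)$. Then $\|c\|_2\le\delta$ and
$$\|J_{U_0}X-c\|_2\le\delta+Cr^{3/2}.\tag{6}$$

*Step 2: reducing the diameter.* Suppose $\delta\le r^{7/5}$. Let $P$ be the spectral projection of $|J_{U_0}|$ for $[0,r^{1/5}]$. By (6), $\|(1-P)X\|_2\le Cr^{6/5}$. The rank of $P$ is at most $(\mu[0,r^{1/5}]+o(1))N^2$.

Cover the ball of radius $2r$ in the range of $P$ by balls of radius $r^{6/5}$. For small $\varepsilon$, the two steps split our subset into at most
$$\exp\Big(CN^2\big(r+\mu[0,r^{1/5}]+o(1)\big)\log\tfrac1r\Big)$$
pieces of diameter at most $Cr^{6/5}\le r^{11/10}$.

*Step 3: iteration.* Put $r_k=\varepsilon^{(11/10)^k}$. Repeat Steps 1 and 2 until $r_k^{7/5}<\delta$, and then apply Step 1 once more. The numbers $\log(1/r_k)$ grow geometrically, so
$$\sum_k\big(r_k+\mu[0,r_k^{1/5}]\big)\log\frac1{r_k}\le C\sqrt\varepsilon+C\int_{[0,\varepsilon^{1/5}]}\log\frac1\lambda\,d\mu(\lambda).$$
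The right side tends to $0$ with $\varepsilon$. Choose $\varepsilon$ so that the total number of pieces is at most $e^{\eta N^2/2}$ for large $N$.

*Step 4: volume.* In a final piece, $r<\delta^{5/7}$. By (6),
$$\|J_{U_0}X-c\|_2^2+\delta^2\|X\|_2^2\le\delta^2(1+C\delta^{1/14})^2.$$
This ellipsoid has volume at most
$$\beta_N(\delta)\,(1+C\delta^{1/14})^{dN^2}\det(J_{U_0}^*J_{U_0}+\delta^2)^{-1/2}.$$
The logarithm of the determinant, divided by $N^2$, tends to $\int\log(\lambda^2+\delta^2)\,d\mu\ge2\Delta$. Summing over the pieces proves the lemma for small $\delta$. ∎

We need one Gaussian estimate. Suppose $\Sigma_N\subset\mathcal H_N$ has GUE measure at least $1/2$, and $\|S\|_2^2\to d$ uniformly on it. Then
$$\mathrm{vol}(\Sigma_N)\ge e^{-o(N^2)}\beta_N(\sqrt d).\tag{7}$$
Indeed, let $a_N$ be the GUE density on the sphere of radius $\sqrt d$. Then $a_N\beta_N(\sqrt d)\le1$, and the density on $\Sigma_N$ is at most $e^{o(N^2)}a_N$.

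**Lemma 4.** *For every $\eta>0$ there is $C$ such that the following holds for all sufficiently small $\delta$. Let $A_N$ be regular. There are sets $\Omega_N(U)$, $U\in A_N$, whose union is regular, such that for large $N$:*

- *$\Omega_N(U)$ lies within distance $C\delta$ of $U$;*
- *$w(\Omega_N(U))$ lies within distance $\delta$ of $w(U)$;*
- *$m(\Omega_N(U))\ge\beta_N(\delta)\,e^{-(\Delta+\eta)N^2}$.*

*Proof.* Choose $\kappa>0$ with $\frac12\int\log(\lambda^2+2\kappa)\,d\mu<\Delta+\eta/2$. Let $R$ bound the norm of $J$ in all unitary representations. Choose a real polynomial $q$ with
$$(a+2\kappa)^{-1/2}\le q(a)\le(a+\kappa)^{-1/2}\qquad(0\le a\le R^2).$$
Put $B=d^{-1/2}q(J^*J)$. Then $\|JB\|_2<1$. Also $B_U$ is positive and bounded below, uniformly in $U$ and $N$.

Let $\Sigma_N(U)$ be the GUE fibres supplied by (AF), and put
$$\Omega_N(U)=\{\Phi_\delta^{B,S}(U):S\in\Sigma_N(U)\}.$$
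Regularity and the first two properties follow from (3) and Lemma 1.

On the convex set $\{\|S\|\le3\}$, write $\Phi_\delta^{B,S}(U)=e^{iX(S)}U$. Differentiating the equation in $S$ and applying Gronwall's inequality gives
$$\|X(S)\|\le C\delta,\qquad\|DX(S)-\delta B_U\|_{2\to2}\le C\delta^2,$$
with $C$ independent of $N$. So for small $\delta$ the map $X$ is injective, with Jacobian at least $(\delta(1-C\delta))^{dN^2}\det B_U$. By (7),
$$m(\Omega_N(U))\ge\beta_N(\delta)\exp\Big(N^2\Big[\int\log q(\lambda^2)\,d\mu-C\delta-o(1)\Big]\Big).$$
This gives the third property. ∎

## 6. Proof of Theorem A and its corollary

Note that $\Gamma=F*_H(H\times\mathbb Z)$. Choose unitaries $(V_N^0,T_N)$ converging to the canonical generators $(v^0,t)$ of $L(H\times\mathbb Z)$. Tensor products, padded by a negligible corner, provide these. We use $T_N$ in (1).

### Lower bound

Fix $\eta>0$ and take $\varepsilon$ from Lemma 3. Let $\mathcal O$ be an open neighbourhood of the law of the generators of $L\Gamma$, and let $\delta$ be small.

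Apply the GUE form of (AF) to $(V_N^0,T_N)$, obtaining sets $\Sigma_N$. Put
$$E_N=\{e^{i\delta S/\sqrt d}\,V_N^0:S\in\Sigma_N\}.$$
This family is regular. For large $N$ it lies within $\delta$ of $V_N^0$, and by (7) it has measure at least $\beta_N(\delta)e^{-\eta N^2}$.

Together with $T_N$, it converges to $(v,t)$, where $v=e^{i\delta s/\sqrt d}v^0$ and $s$ is a semicircular tuple free from $(v^0,t)$. This law is invariant under $t\mapsto\zeta t$ for $|\zeta|=1$. Hence $E_{W^*(v)}(t^n)=0$ for $n\ne0$.

Apply Lemma 2 with $\gamma=\delta^2$ and a finite set $L\subset F\setminus H$. Apply (AF) to $E_N\times\{T_N\}$, and let $\Omega_N=\Psi(G_N)$. Then $\Omega_N$ is regular. For large $N$, $w(\Omega_N)$ lies within $\delta+\delta^2$ of $V_N^0$, and
$$m(\Omega_N)\ge\beta_N(\delta)e^{-2\eta N^2}.\tag{8}$$
Moreover $\Omega_N\times\{T_N\}$ converges to $(u',t)$, where $u'=\Psi(v,z)$ and $z$ is free from $(v,t)$.

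We claim that the law of $(u',t)$ lies in $\mathcal O$ when $L$ is large and $\delta$ is small. Only finitely many words need to be checked. The relators hold in $(u',t)$ up to $O(\delta)$ in $\|\cdot\|_2$. Modulo the relators, every word is conjugate to one of three kinds.

- *An element of $F$.* Its trace is correct because $u'$ is free Haar.
- *An element $gt^n$ with $g\in H$ and $n\ne0$.* Its trace vanishes by the symmetry $t\mapsto\zeta t$.
- *A product $g_1t^{n_1}\cdots g_kt^{n_k}$ with $g_i\in F\setminus H$ and $n_i\neq0$.* Put these $g_i$ in $L$. The algebras $W^*(v,z)$ and $W^*(v,t)$ are free with amalgamation over $W^*(v)$. Centering each $g_i(u')$ over $W^*(v)$ and using Lemma 2(c) bounds the trace by $k2^k\delta^2$.

This proves the claim, so $\Omega_N\subset\Xi_N(\mathcal O)$ for large $N$. Dividing (8) by the bound of Lemma 3 gives
$$K_{\varepsilon/2}(\Xi_N(\mathcal O))\ge(1+\delta)^{-dN^2}e^{(\Delta-3\eta)N^2}.$$
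The scale $\varepsilon$ does not depend on $\mathcal O$ or $\delta$. Hence $h(L\Gamma)\ge\Delta$.

### Upper bound

Let $c<h(L\Gamma)$ and $\eta>0$. By (1) and a diagonal argument, there are $\varepsilon>0$ and, along a subsequence, $\varepsilon$-separated sets $A_N$ with $|A_N|\ge e^{cN^2}$, such that $A_N\times\{T_N\}$ converges to the generators of $L\Gamma$.

The tuples in $w(A_N)$ asymptotically commute with $T_N$. So for every $k$ they are asymptotically block diagonal for the spectral projections of $T_N$ on $k$ equal arcs. Those block-diagonal tuples form a space of real dimension $(2d/k+o(1))N^2$. It follows that $w(A_N)$ has covering number $e^{o(N^2)}$ at every fixed scale.

Fix a small $\delta$. After losing a factor $e^{o(N^2)}$ in cardinality, we may assume that $w(A_N)$ lies in a ball of radius $\delta^2$.

For small $\delta$, the sets $\Omega_N(U)$ of Lemma 4 are disjoint. Their union is regular, and $w$ maps it into a ball of radius $\delta+\delta^2$. Theorem C(1) gives a regular $E_N$, contained in a ball of radius $\delta+2\delta^2$, with
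$$m(E_N)\ge\beta_N(\delta)\,e^{(c-\Delta-\eta-o(1))N^2}.$$
Lemma 3 for the identity word map gives $m(E_N)\le\beta_N(\delta+2\delta^2)e^{\eta N^2}$. Hence
$$c\le\Delta+2\eta+d\log(1+2\delta),$$
and so $h(L\Gamma)\le\Delta$.

### Torsion

The presentation complex of $\Gamma$ is aspherical, since it is a graph of graphs with $\pi_1$-injective edge maps. The circle labelled $t$ is $L^2$-acyclic with torsion zero, as $\det(t-1)=1$. Relative to this circle, the only differential goes from degree 2 to degree 1, and its matrix is $(t-1)J$. The sum formula for torsion [L, Ch. 3] gives $\rho^{(2)}(\Gamma)=-\Delta$. This proves Theorem A. ∎

### Proof of the Corollary

Put $w_0=x(xy_1)\cdots(xy_{d-1})x$ and $w=(w_0,y_1,\dots,y_{d-1})$. Then $J$ is triangular with diagonal $(a,1,\dots,1)$, where
$$a=1+p_1+\dots+p_d,\qquad p_1=x,\quad p_{j+1}=p_jxy_j .$$
The $p_j$ form a basis of $F$.

*Claim.* If $f\in\ell^2(F)$ and $fa$ is finitely supported, then $f$ is finitely supported. If $fa=0$, then $f=0$.

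Take two copies of $F$, and join $u$ in the first copy to $u,up_1,\dots,up_d$ in the second. This graph is the $(d+1)$-regular tree, and $(fa)(v)=\sum_{u\sim v}f(u)$. Root the tree in the second copy.

Suppose $fa$ vanishes on all descendants of $u$. For each of the $d$ children $v$ of $u$, the values of $f$ on the $d$ children of $v$ sum to $-f(u)$. By Cauchy–Schwarz,
$$\sum_{u'\text{ grandchild of }u}|f(u')|^2\ge|f(u)|^2 .$$
Iterating and using $f\in\ell^2$ gives $f(u)=0$. This proves both parts of the claim.

In particular $\ker J=0$. Now suppose $\partial g=(f,f_1,\dots,f_{d-1})J$ with entries in $L(F)$. The $x$-coordinate and the claim give $f\in\mathbb CF$. The other coordinates then give $f_i\in\mathbb CF$. Fox's fundamental formula yields
$$g-1=f(w_0-1)+\sum_if_i(y_i-1).$$
Applying both sides to the coset $H$ in $\mathbb C[F/H]$ gives $gH=H$. So $(*)$ holds.

By Ben Aribi's computation [BA], the Fuglede–Kadison determinant of $1+p_1+\dots+p_d$ is $d^{d/2}(d+1)^{-(d-1)/2}$. This gives the stated entropies, which are positive and strictly increasing in $d$.

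A finite conjugacy class in the nondegenerate amalgam $F*_H(H\times\mathbb Z)$ lies in $H$. Since $F$ is ICC, so is $\Gamma_d$. Formula (2) completes the proof. ∎

## 7. Proof of Theorem B

We build a chain of algebras $\mathbb M_{2^j}\otimes L(\mathbb F_{D_j})$ with $D_j$ of order $2^j$. The microstates of the $j$th algebra have about $2^{-j}N^2$ parameters modulo conjugation. Earlier generators will be $\exp(O(2^j))$-Lipschitz functions of these parameters, which keeps $h$ finite. Each inclusion can be almost undone inside a free group factor, which will embed the limit there and keep $h$ positive.

Write $\mathcal L=L(\mathbb F_\infty)$. The *degree* of an element of a group ring, or of a matrix over one, is the largest word length in its support.

### 7.1. Halving the number of generators

**Lemma 5.** *Let $d\ge3$, $D=2d-2$ and $n,\ell\ge1$. There are an injective homomorphism $\iota:\mathbb F_D\to\mathbb F_{d+3}$ and an embedding $\rho:L(\mathbb F_{d+3})\to L(\mathbb F_D)*L(\mathbb F_3)$ such that:*

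- *$\iota$ sends generators to words of length at most $\Lambda=d\ell\,(4\lceil\log_2(d^2\ell)\rceil+3)$;*
- *every $f\in\mathbb C\mathbb F_D$ of degree at most $n$ satisfies*
$$\|\rho\iota(f)-f\|_2\le6\sqrt{dn/\ell}\;\|f\|_2 .$$

The factor $\sqrt n$ is essential. With $n$ in its place, the entropy bound in §7.3 would diverge.

*Proof.* **The words.** Put $r=d-2$. Let $\mathbb F_D$ have basis $x_1,\dots,x_d,z_1,\dots,z_r$. Let $G=\mathbb F_{d+3}$ have basis $x_1,\dots,x_d,y_1,y_2,y_3$.

Take disjoint ordered index sets $I_1,\dots,I_r$, each of size $d\ell$. Label each index $\alpha$ by $k(\alpha)\in\{1,\dots,d\}$, using every label $\ell$ times in every $I_i$. Write $i(\alpha)=i$ for $\alpha\in I_i$. Choose distinct positive words $b_\alpha$ in $y_1,y_2$ of length $\lceil\log_2(d^2\ell)\rceil$, and put
$$c_\alpha=b_\alpha y_3b_\alpha^{-1},\qquad w_i=\prod_{\alpha\in I_i}c_\alpha x_{k(\alpha)}c_\alpha^{-1}.$$
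Define $\iota(x_k)=x_k$ and $\iota(z_i)=w_i$. The $x_k$ and the $c_\alpha x_{k(\alpha)}c_\alpha^{-1}$ form a free family, so $\iota$ is injective. The length bound is immediate.

In this proof, $J$ denotes the $r\times d$ matrix of Fox derivatives of $w$ with respect to $x$. Thus
$$J_{ik}=\sum_{\alpha\in I_i,\ k(\alpha)=k}p_\alpha,\qquad p_\alpha=\Big(\prod_{\alpha'\in I_{i(\alpha)},\ \alpha'<\alpha}c_{\alpha'} x_{k(\alpha')}c_{\alpha'}^{-1}\Big)c_\alpha .$$
The family $(x_k,p_\alpha)$ comes from the free family $(x_k,c_\alpha)$ by triangular Nielsen moves. So the $p_\alpha$ are free.

**A spectral gap.** We may compute in the regular representation of the free group on the $p_\alpha$. Let $P_\alpha$ project onto the reduced words beginning with $p_\alpha$. Then
$$(J^*\xi)_k=\sum_{k(\alpha)=k}p_\alpha^{-1}(1-P_\alpha)\xi_{i(\alpha)}+\sum_{k(\alpha)=k}p_\alpha^{-1}P_\alpha\xi_{i(\alpha)} .$$
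The terms of the first sum have disjoint supports. Summed over $k$, their squared norms total at least $(d\ell-1)\|\xi\|^2$. By Cauchy–Schwarz, the squared norms of the second sums total at most $r\ell\|\xi\|^2$. Therefore
$$\|J^*\xi\|\ge\big(\sqrt{d\ell-1}-\sqrt{(d-2)\ell}\big)\|\xi\|\ge\tfrac12\sqrt{\ell/d}\;\|\xi\| .$$

Put $B=J^*q(JJ^*)$, where the real polynomial $q$ approximates $\lambda\mapsto1/\lambda$ on the spectrum of $JJ^*$. We can arrange $\|B\|\le3\sqrt{d/\ell}$ with $\|JB-1\|_2$ arbitrarily small.

Let $\chi:G\to\mathbb Z$ be the exponent sum of $y_3$. It vanishes on $\iota(\mathbb F_D)$, and $\chi(p_\alpha)=1$. So the entries of $B$ are supported on $\{\chi=-1\}$.

**The embedding.** Work in $W^*(x,z,y)=L(\mathbb F_D)*L(\mathbb F_3)$. The tuple $(x,y,zw^{-1})$ is free Haar. Put $S=\arg(zw^{-1})$, and run the flow with coefficients $B$, keeping $y$ fixed. By Lemma 1(a), setting $\rho(x)=x(1)$ and $\rho(y)=y$ defines an embedding.

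Put
$$z(s)=e^{i(1-s)S}\,w(x(s),y).$$
The path $f(x(s),z(s))$ joins $f$ to $\rho\iota(f)$, and we bound its speed. By the calculation (4), the derivatives of the $z$-letters contribute at most $C_{n,D}\|JB-1\|_2\|f\|_2$. We can make this as small as we wish.

For the $x$-letters, Lemma 1(a) lets us compute norms with $x(s)$ replaced by $x$. For $p\in\mathbb F_D$, write $\tilde p=p(x,e^{i(1-s)S}w)$. Then $\tilde p=a_p\,\iota(p)$, where $a_p$ is a unitary in
$$Q_0=W^*(S_{i,u}:\chi(u)=0),\qquad S_{i,u}=uS_iu^{-1}.$$

Let $g\in\mathbb F_D$ be a reduced word of length at most $n$. Its row of $x$-derivatives is a signed sum $\sum\pm p\,e_k$ over at most $n$ distinct pairs $(p,k)$. Its $x$-letters contribute
$$Y_g=i\sum\pm\tilde p\,(B_{(x,y)}S)_k\,\tilde p^{-1}\,\tilde g .$$
This lies in $Q\,\iota(g)$, where $Q$ is generated by all the $S_{i,u}$. As $\iota$ is injective, the $Y_g$ are mutually orthogonal.

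Moreover, $Y_g\tilde g^{-1}$ is a linear combination of elements $a_pS_{i,u}a_p^*$ with $\chi(u)=-1$. These $S_{i,u}$ are centered and free from $Q_0$. Hence, for unitaries $a,a'\in Q_0$,
$$\langle aS_{i,u}a^*,\,a'S_{i',u'}a'^*\rangle=\sigma^2\,\delta_{ii'}\delta_{uu'}\,|\tau(a'^*a)|^2 .$$
This is the Gram matrix of the vectors $\sigma\,ue_i\otimes\zeta_a$, where $\zeta_a=a\otimes\bar a$ is a unit vector. Right multiplication by $B$ on rows has norm at most $\|B\|$, and the rows $\iota(p)e_k$ are orthonormal. Therefore
$$\|Y_g\|_2=\sigma\Big\|\sum\pm\big(\iota(p)e_kB\big)\otimes\zeta_{a_p}\Big\|\le\sigma\|B\|\sqrt n .$$

By orthogonality, the $x$-letters contribute at most $3\sigma\sqrt{dn/\ell}\,\|f\|_2$ to the speed. Since $3\sigma=\sqrt3\,\pi<6$, the lemma follows. ∎

### 7.2. Halving the matrix size

**Lemma 6.** *For each $D$ there is an embedding $\iota':L(\mathbb F_D)\to\mathbb M_2\otimes L(\mathbb F_{4D})$ with the following properties.*

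- *It sends each generator $u_i$ to a unitary polynomial of degree at most $3$. This polynomial is 3-Lipschitz in operator norm on unitary inputs.*
- *For every $\gamma>0$ there is an embedding $\rho':\mathbb M_2\otimes L(\mathbb F_{4D})\to L(\mathbb F_D)*\mathbb M_2$ with $\|\rho'\iota'(u_i)-u_i\|<\gamma$.*

*Proof.* Put
$$W(a,b,c,\theta)=\begin{pmatrix}a&0\\0&b\end{pmatrix}\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}\begin{pmatrix}1&0\\0&c\end{pmatrix}.$$
This is a $*$-polynomial of degree 3 in $a,b,c,e^{i\theta}$. Each factor is 1-Lipschitz in these unitaries, since the middle one is conjugate to $\mathrm{diag}(e^{i\theta},e^{-i\theta})$ by a scalar matrix.

By the cosine–sine decomposition, a Haar unitary of size $2N$ is distributed as $W(A,B,C,\Theta)$. Here the four matrices are independent, $A,B,C$ are Haar, and $\Theta$ is unitarily invariant. The spectral law of $\Theta$ tends to the uniform law on $[0,\pi/2]$, which is the angle distribution of two free projections of trace $1/2$.

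Now let $a_i,b_i,c_i$ be Haar unitaries and $\theta_i$ be uniform on $[0,\pi/2]$, all free. By asymptotic freeness, the $u_i=W(a_i,b_i,c_i,\theta_i)$ form a free Haar tuple that is free from $\mathbb M_2$. Polar decompositions of the entries of $u_i$ recover $a_i,b_i,c_i,\theta_i$. Thus
$$L(\mathbb F_D)*\mathbb M_2=\mathbb M_2\otimes W^*(a_i,b_i,c_i,\theta_i:i\le D).\tag{9}$$

For $\theta\in[0,2\pi)$, let $\hat\theta=\arccos|\cos\theta|$. Let $e_1,e_2$ be the signs of $\cos\theta$ and $\sin\theta$. Then
$$W(a,b,c,\theta)=W(ae_1,\,be_2,\,e_1e_2c,\,\hat\theta).\tag{10}$$
Multiplying the Haar unitaries $a,b,c$ by these functions of $\theta$ does not change their joint law with $\theta$. So for a free Haar tuple $(a_i,b_i,c_i,e^{i\theta_i})_i$, the formula $\iota'(u_i)=W(a_i,b_i,c_i,\theta_i)$ defines an embedding.

To construct $\rho'$, choose a Borel map $\psi:[0,\pi/2]\to[0,2\pi)$ that sends uniform measure to uniform measure and satisfies $|\widehat{\psi(\theta)}-\theta|\le\gamma/2$. Such a map is obtained by cutting $[0,\pi/2]$ into short intervals and spreading each over its four preimages under $\theta\mapsto\hat\theta$.

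In the right side of (9), let $e_{1,i},e_{2,i}$ be the signs associated with $\psi(\theta_i)$. The unitaries
$$a_ie_{1,i},\qquad b_ie_{2,i},\qquad e_{1,i}e_{2,i}c_i,\qquad e^{i\psi(\theta_i)}$$
form a free Haar tuple, and so define $\rho'$. By (10), $\rho'\iota'(u_i)=W(a_i,b_i,c_i,\widehat{\psi(\theta_i)})$, which is within $\gamma$ of $u_i$. ∎

### 7.3. The inductive limit

Fix a small $\varepsilon>0$, to be chosen below. Put
$$\varepsilon_j=2^{-j-1}\varepsilon,\qquad D_j=20\cdot2^j-16,\qquad d_j=D_j/2+1 .$$
Then $D_0=4$ and $D_{j+1}=4(d_j+3)$. Starting from $n_0=1$, define
$$\ell_j=\lceil144\,d_jn_j\varepsilon_j^{-2}\rceil,\qquad n_{j+1}=3\Lambda_jn_j,$$
where $\Lambda_j$ is the length bound of Lemma 5 for $(d_j,\ell_j)$.

Compose Lemmas 5 and 6, with $\gamma$ small enough. Since $L(\mathbb F_3)*\mathbb M_2$ embeds in $\mathcal L$, we obtain embeddings
$$\iota_j:L(\mathbb F_{D_j})\to\mathbb M_2\otimes L(\mathbb F_{D_{j+1}}),\qquad \rho_j:\mathbb M_2\otimes L(\mathbb F_{D_{j+1}})\to L(\mathbb F_{D_j})*\mathcal L$$
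such that
$$\|\rho_j\iota_j(f)-f\|_2\le\varepsilon_j\|f\|_2\qquad(\deg f\le n_j).\tag{11}$$

Let $M_j=\mathbb M_{2^j}\otimes L(\mathbb F_{D_j})$, with inclusions $\mathrm{id}\otimes\iota_j$. Their tracial inductive limit $M$ is a $\mathrm{II}_1$ factor.

Let $X_i$ be the tuple of matrix units and group generators of $M_i$. For $j\ge i$, it is a tuple of matrix polynomials of degree at most $n_j$ in the group generators of $M_j$. These polynomials are $n_j$-Lipschitz in operator norm on unitary inputs.

**Growth.** Put $a_j=\log(3n_j)$. The definitions give
$$a_{j+1}\le2a_j+\log a_j+C(j+1),$$
with $C$ depending only on $\varepsilon$. First this gives $a_j=O(3^j)$, so $\log a_j=O(j+1)$. Substituting back and dividing by $2^{j+1}$ gives
$$\log n_j\le C_0\,2^j.\tag{12}$$

**Finite entropy.** Fix $i$ and $\delta>0$, and let $j\ge i$. Sufficiently accurate microstates for $X_j$ can be put in a standard form, by a unitary conjugation and an arbitrarily small $\|\cdot\|_2$-perturbation. In this form they consist of exact matrix units and unitaries $1\otimes U$, with $U\in U(\lfloor N/2^j\rfloor)^{D_j}$, up to a negligible corner.

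The corresponding microstate for $X_i$ is an $n_j$-Lipschitz function of $U$. Taking an operator-norm net of the possible $U$ gives
$$h_\delta(X_i:M)\le\frac{D_j}{4^j}\log\frac{C_in_j}{\delta}.$$
Let $j\to\infty$ and use (12). We obtain $h_\delta(X_i:M)\le20C_0$ for all $i$ and $\delta$. Hence $h(M)\le20C_0$.

**Embedding.** For any tracial algebra $P$, the algebra $\mathbb M_k\otimes(P*\mathcal L)$ embeds in $(\mathbb M_k\otimes P)*\mathcal L$, identically on $\mathbb M_k\otimes P$. Indeed, compressing free semicircular generators of $\mathcal L$ by $e_{11}$ gives a free semicircular family that is free from the corner $P$ [V1].

So $\mathrm{id}\otimes\rho_j$ yields an embedding $\kappa_j:M_{j+1}\to M_j*\mathcal L$. Using a new copy of $\mathcal L$ at each step, define
$$\pi_0=\mathrm{id},\qquad\pi_{j+1}=(\pi_j*\mathrm{id})\circ\kappa_j .$$
Each $\pi_j$ embeds $M_j$ in
$$\mathcal N=L(\mathbb F_4)*\mathcal L*\mathcal L*\cdots\cong\mathcal L .$$

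Apply (11) entrywise. For every entry $f$ of $X_i$ and every $j\ge i$,
$$\|\pi_{j+1}(f)-\pi_j(f)\|_2\le\varepsilon_j .$$
The $\pi_j$ therefore converge in $\|\cdot\|_2$ on the $*$-algebra generated by the $X_i$. The limit is a trace-preserving $*$-homomorphism, and it extends to an embedding $\pi:M\to\mathcal N$. The generators $u=(u_1,\dots,u_4)$ of $M_0$ satisfy $\|\pi(u)-u\|_2\le2\varepsilon$.

**Positive entropy.** The tuple $u$ is part of a free Haar generating family of $\mathcal N$. So, for any finite tuple $Y$ in $\mathcal N$, Haar-most elements of $U(N)^4$ extend to accurate microstates for $(u,Y)$.

The $\delta$-neighbourhood of one conjugation orbit has measure at most $(C/\delta)^{N^2}(C\delta)^{4N^2}$. Hence $h_{\delta_0}(u:\mathcal N)>0$ for some absolute constant $\delta_0>0$. Choose $\varepsilon=\delta_0/4$. Then
$$h(M)\ge h_\varepsilon(\pi(u):\mathcal N)\ge h_{4\varepsilon}(u:\mathcal N)>0 .$$

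**Finite generation.** The algebras $\mathbb M_{2^j}$ generate a hyperfinite factor $\mathcal R\subset M$. The series $\sum_j2^{-j}\lceil\sqrt{D_j}\rceil$ converges. So for all large $j$ we can choose mutually orthogonal diagonal projections $q_j\in\mathbb M_{2^j}$ of rank $\lceil\sqrt{D_j}\rceil$.

Choose a contraction $b_j\in q_jM_jq_j$ whose matrix entries include nonzero multiples of all $D_j$ group generators. Then $\mathcal R$ and $\sum_jb_j$ generate $M$. As $\mathcal R$ is finitely generated, so is $M$. Since $h(M)<\infty$, all its finite generating sets have free entropy dimension at most $1$.

**Conclusion.** We have $0<h(M)<\infty$. By Rădulescu's theorem [R], $\mathcal L^s\cong\mathcal L$ for every $s>0$. So every amplification $M^s$ embeds in $\mathcal L\subset L(\mathbb F_2)$.

By (2), the entropies $h(M^s)$ take every value in $(0,\infty)$, and each $M^s$ has trivial fundamental group. Amenable $\mathrm{II}_1$ factors have $h=0$ and interpolated free group factors have $h=\infty$, so $M^s$ is neither. This proves Theorem B. ∎
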